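\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,enumerate}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\Cy}{\mathbf C}
\newcommand{\Ub}{\mathbf U}
\newcommand{\Hb}{\mathbf H}
\newcommand{\p}{\mathbf p}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\dimM}{\overline{\dim}_M}
\newcommand{\dimH}{\dim_{\mathcal H}}
\DeclareMathOperator{\Sing}{Sing}
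\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title[A Minkowski bound without center manifolds]{A Minkowski bound for the singular set of area minimizing currents, without center manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Skorobogatova's bound $m-2$ on the upper Minkowski dimension of the singular points of density at least $Q$ of an $m$-dimensional area minimizing current, away from those of density at least $Q+1$. No center manifold is used, and Almgren's Hausdorff dimension bound is a by-product. We compare the current with one classical minimal surface at a time and carry the frequency function from each surface to the next. For finitely many $Q$, depending on the dimensions, we need one density hypothesis beyond the printed statement. The original argument requires a stronger form of the same hypothesis.
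\end{abstract}
\keywords{area minimizing currents, singular set, Minkowski dimension, frequency function}
\maketitle

\section{Introduction and Main Results}

The oriented Plateau problem can be solved in the class of integral currents, but its solutions may have singularities. We study the size of the singular set in the following setting.

\begin{assumption}\label{asm}
$T$ is an integral current of dimension $m\ge2$ that minimizes area in an embedded submanifold $\Sigma\subset\R^{m+n}$ of dimension $m+\bar n$ and class $C^{3,\eps_0}$, where $0<\eps_0<1$.
\end{assumption}

A point of $\spt T\setminus\spt\partial T$ belongs to $\Reg T$ if $\spt T$ is a $C^{1,\alpha}$ submanifold near it, and to $\Sing T$ otherwise. Let $\Sing_{\ge t}T$ be the set of singular points with density $\Theta(T,\cdot)\ge t$. Almgren \cite{Alm} proved that
\begin{equation}\label{Almgren}
\dimH(\Sing T)\le m-2,
\end{equation}
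and De Lellis \& Spadaro \cite{DS3,DS45} gave a new proof valid under Assumption~\ref{asm}. Skorobogatova \cite{Sk} built on their work to estimate the upper Minkowski dimension $\dimM$. Finer results followed in \cite{DSk,CS,KW}. All these proofs use center manifolds, although Krummel \& Wickramasekera \cite{KW} need them only at a special class of branch points.

Let $\Theta_*=\Theta_*(m,\bar n)$ be the infimum of the vertex densities of the nonzero area minimizing $m$-dimensional cones without boundary in $\R^{m+\bar n}$, other than planes of multiplicity one. Allard's theorem gives $\Theta_*>1$.

\begin{theorem}\label{main}
Let $T$ be as in Assumption~\ref{asm}, let $Q\ge1$ be an integer, and let $K\subset\R^{m+n}\setminus(\spt\partial T\cup\Sing_{\ge Q+1}T)$ be compact. If $Q\ge 2$, suppose that
\begin{equation}\label{gap}\tag{$*$}
K\cap\Sing_{\ge Q\Theta_*}T=\emptyset .
\end{equation}
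Then $\dimM(\Sing_{\ge Q}T\cap K)\le m-2$.
\end{theorem}

Condition \eqref{gap} is automatic when $Q\ge1/(\Theta_*-1)$. In particular it is automatic when $m=2$, since then $\Theta_*=2$. In all cases the excluded points form a small set.

\begin{lemma}\label{nonint}
Let $T,Q,K$ be as above, without \eqref{gap}. Then $\dimM(\Sing_{\ge Q+\eps}T\cap K)\le\max\{m-3,0\}$ for every $\eps>0$.
\end{lemma}

\begin{remark}[Where we fall short of the printed statement]\label{short}
Theorem~1.2 of \cite{Sk} is stated without \eqref{gap}. \emph{We do not prove it in that form when $2\le Q<1/(\Theta_*-1)$.} This range can be nonempty, as Simons' cone has density below $3/2$.

The argument of \cite{Sk} does not reach that case either. It bounds the dimension of $\Sing_{\ge Q+\eps}T\cap K$, and of the \emph{compact subsets} of $\Sing_{\ge Q}T\setminus\Sing_{\ge Q+\eps}T$, for a small $\eps$ with $Q+\eps<Q\Theta_*$. It then passes to the whole set by a countable exhaustion; see \cite[Section~3 and Remark~4.2]{Sk}. This last step is not justified, because $\dimM$ is not stable under countable unions. Theorem~\ref{main} and Lemma~\ref{nonint} contain both dimension bounds obtained before that step. Removing \eqref{gap} seems to require strong unique continuation for the separation of the sheets at points where $T$ resembles $Q$ copies of a singular cone.
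\end{remark}

Beyond textbook material, our proof uses only the theory of Dir-minimizers and the Lipschitz approximation theorems over a \emph{plane}. Both are also inputs of \cite{Sk}. We do not use \eqref{Almgren}, center manifolds and their normal approximations, splitting before tilting, a lower frequency bound, or quantitative stratification.

Several ideas come from earlier work. The frequency function is Almgren's, and the weight in it is of the kind used by Kukavica \cite{Ku}. The reduction to blow-ups with moving centers and the argument of Section~\ref{s:nonint} follow \cite{Sk}. Frequency functions of a minimizing current relative to a plane and to a fixed minimal surface appear in \cite{KW} and in Brena \& Decio \cite{BD}, respectively. Brena, De Lellis \& Franceschini \cite{BDF} improve a minimal comparison surface by means of the average of the sheets, and Proposition~\ref{refit} is a version of their idea. The closest scheme is in the OpenAI preprints \cite{OAI} on stationary varifolds, where minimal graphs fitted at many locations and scales are glued into a reference surface for a frequency estimate. Our main contribution is the iteration of Section~\ref{s:bounds}, which makes gluing unnecessary.

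\section{Notation}

Balls in $\R^{m+n}$ and $\R^m$ are denoted by $\B_r(z)$ and $B_r(x)$, and $\Cy_r=B_r\times\R^n$. The images of a current $T$ and a set $S$ under $z'\mapsto(z'-z)/r$ are $T_{z,r}$ and $S_{z,r}$. For $Q$-valued maps $f=\sum_i\cur{f_i}$, their averages $\boldsymbol\eta\circ f$ and their graphs we follow \cite{DS1,DS2}. Integrals over subsets of $\R^{m+n}$ are taken with respect to the mass measure of the current under discussion. We set $\beta=\eps_0/2$. Constants $C,c>0$ depend only on $m,n,\bar n,Q,\eps_0$. When a margin $\delta$ has been specified,
\[
X\lesssim Y\quad\text{means}\quad X\le C\delta^{-C}Y .
\]
The small constants $a_0,a,\kappa_0,h_0,1/j_0,\bar\eps$ introduced below are chosen in this order.

\section{Key preliminary results}\label{s:prelim}

We use freely the monotonicity formula, compactness of minimizing currents, the constancy theorem and Allard's theorem \cite{Sim}, as well as linear elliptic theory and the basic Sobolev theory of $Q$-valued maps \cite{DS1}. By Almgren's stratification \cite[\S35]{Sim}, the points of non-integer density have Hausdorff dimension at most $m-3$ (there are none if $m=2$), and a minimizing cone not supported in a plane has at most $m-2$ independent directions of translation invariance. The other results that we quote are the following two.

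\begin{theorem}[{\cite[Proposition~3.2, Theorem~2.4]{DS3}}]\label{approx}
Let $T$ be an integral current with bounded support that has no boundary in $\Cy_{4r}$, $r\le1$, and projects there to $Q\cur{B_{4r}}$. Let $\vec\pi_0$ orient $\R^m$, and put
\[
\mathbf e(Z)=\|T\|(Z\times\R^n)-Q|Z|=\tfrac12\int_{Z\times\R^n}|\vec T-\vec\pi_0|^2,\qquad E=\mathbf e(B_{4r})/|B_{4r}| .
\]
\begin{enumerate}[(a)]
\item If $16^mE<\lambda^2<1$, there is a $C\lambda$-Lipschitz $Q$-valued map on $B_{3r}$ whose graph equals $T$ over the set where the non-centered maximal function of $\mathbf e$ is less than $\lambda^2$.
\item There are $\eps_1>0$ and $\gamma_1\in(0,\frac12]$ with the following property. Suppose that $T$ minimizes area in a graph $\Sigma$, and that $E$, the slope of $\Sigma$ and $\mathbf A=\sup|A_\Sigma|$ are less than $\eps_1$. Put $\bar E=E+r^2\mathbf A^2$. Then there is a $Q$-valued map $f$ on $B_r$ whose graph equals $T$ outside $Z\times\R^n$, for some $Z\subset B_r$, and
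\[
\Lip f\le C\bar E^{\gamma_1},\qquad |Z|+\Big|\mathbf e(B_r)-\tfrac12\int_{B_r}|Df|^2\Big|\le C\bar E^{1+\gamma_1}r^m .
\]
\end{enumerate}
\end{theorem}

In (b), expanding the area of the graph over $B_r\setminus Z$ gives $\mathbf e(Z)\le C\bar E^{1+\gamma_1}r^m$. Since $|\vec T-\vec\pi_0|\le C\Lip f$ over $B_r\setminus Z$, we obtain the only consequence of (b) that we need:
\begin{equation}\label{planar}
\int_{\Cy_r}|\vec T-\vec\pi_0|^3\le C\bar E^{1+\gamma_1}r^m .
\end{equation}
We fix $\gamma=\min\{2\gamma_1/(m+2),\beta\}$.

\begin{theorem}[{\cite[Theorem~3.9, Proposition~3.22]{DS1}}]\label{linear}
There is $\alpha=\alpha(m,Q)\in(0,1)$ such that every locally Dir-minimizing $Q$-valued map $f$ on $B_{1/2}$ is continuous and satisfies $[f]_{C^{0,\alpha}(B_{1/4})}\le C\|Df\|_{L^2}$. If $\boldsymbol\eta\circ f\equiv0$ and $f\not\equiv Q\cur0$, then $\dimH\{f=Q\cur0\}\le m-2$.
\end{theorem}

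To pass from Hausdorff to Minkowski dimension we use a local form of the covering lemma of Almgren and White \cite{Wh}, \cite[Lemma~3.1]{Sk}. It is proved in Section~\ref{s:cover}.

\begin{lemma}\label{cover}
Let $S$ be compact, $z_0\in S$ and $s>0$. Suppose that $\mathcal H^s(S_\infty)=0$ whenever $S_\infty$ is a Hausdorff limit of $S_{z_k,r_k}\cap\overline\B_1$ with $S\ni z_k\to z_0$ and $r_k\to0$. Then $\dimM(S\cap\B_r(z_0))\le s$ for some $r>0$.
\end{lemma}

\section{Reduction to flat blow-ups}\label{s:reduction}

Let $S=\Sing_{\ge Q}T\cap K$, which is compact, and let $z_0\in S$. A \emph{blow-up at $z_0$} is a limit $(T_\infty,S_\infty)$ of $(T_{z_k,r_k},S_{z_k,r_k}\cap\overline\B_1)$ with $S\ni z_k\to z_0$ and $r_k\to0$. The current $T_\infty$ has no boundary and minimizes area in $T_{z_0}\Sigma$. By monotonicity and upper semicontinuity of the density,
\begin{equation}\label{densities}
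\|T_\infty\|(\B_r(z))\le\Theta(T,z_0)\,\omega_mr^m\ \text{ for all }z,r,\qquad 0\in S_\infty\subset\{\Theta(T_\infty,\cdot)\ge Q\}.
\end{equation}
A blow-up is \emph{flat} if $T_\infty=Q\cur\pi$ for an oriented plane $\pi$. We call $z_0$ \emph{rigid} if every blow-up at $z_0$ with $0\in\Reg T_\infty$ is flat. Sections~\ref{s:sheets}--\ref{s:persist} prove the following.

\begin{theorem}\label{flat}
If $z_0$ is rigid, then $\dimH S_\infty\le m-2$ for every flat blow-up at $z_0$.
\end{theorem}

Let us first apply this when $\Theta(T,z_0)=Q$. By \eqref{densities} and monotonicity, every $T_\infty$ is a cone, invariant under translation along each vector of $S_\infty$. So $z_0$ is rigid, and $\dimH S_\infty\le m-2$ for the non-flat blow-ups as well. Lemma~\ref{cover} therefore applies at $z_0$ for every $s>m-2$. Each singular point of integer density $Q$ has a compact neighborhood $K$ that avoids $\spt\partial T\cup\Sing_{\ge Q+1}T$. Together with the stratification, \emph{this proves \eqref{Almgren}}. In Section~\ref{s:nonint} we use \eqref{Almgren} to treat the remaining points of $S$.

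\section{Overview of the remaining argument}

Suppose that $T$ is at $L^2$ distance $h$ from a minimal surface $M$. Section~\ref{s:sheets} proves two estimates that gain a power of $h$, even when $h$ is much smaller than the curvature of $M$. First, the cubic errors in the first variation of $T$ are at most $h^{2+\gamma}$. This makes the frequency relative to $M$ almost monotone. Second, $M$ can be replaced by a minimal surface that is within about $h^{1+\beta}$ of the average of $T$.

Both estimates survive if we give up only a margin $\delta=h^a$ of the domain. We can therefore shrink the radius by about $\delta$, replace the surface, and repeat. Each replacement changes the frequency by much less than $\delta$, and the errors decay geometrically whenever the frequency exceeds $3$. Hence the frequency stays bounded. After division by $h$, the current converges to a nontrivial Dir-minimizer of average zero, which vanishes on $S_\infty$.

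\section{Comparison with Minimal Surfaces}\label{s:sheets}

\subsection{Reference surfaces}

A minimizing current $T$ is \emph{$\eps$-flat} if $0\in\spt T$, $\partial T\res\B_4=0$, $\|T\|(\B_4)\le(Q+1)\omega_m4^m$, and there are orthonormal coordinates $(x,y,y')\in\R^m\times\R^{\bar n}\times\R^{n-\bar n}$ with these properties:
\begin{itemize}
\item in $\B_4$, $\Sigma$ is the graph $y'=\Psi(x,y)$ of a map on the ball of radius $4$, with $\Psi(0)=0$, $D\Psi(0)=0$ and $\mathbf c(\Sigma):=\|D^2\Psi\|_{C^{1,\eps_0}}\le\eps$;
\item $|y|\le\eps$ on $\spt T\cap\B_4$, and $T\res(\B_4\cap\Cy_3)$ projects to $Q\cur{B_3}$.
\end{itemize}
Let $T$ be $\eps$-flat with $\eps\le\kappa_0$. A \emph{reference surface} is a connected, relatively closed $m$-dimensional $C^{2,\beta}$ submanifold $M$ of $\Sigma\cap\B_4$ such that
\[
\kappa:=\|A\|_{C^{0,\beta}}+\mathbf c(\Sigma)\le\kappa_0,\qquad\dist(\cdot,M)\le\kappa_0\ \text{ on }\spt T\cap\B_{1/4}.
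\]
Here $A$ is the second fundamental form of $M$ in $\R^{m+n}$. This notion does not depend on the coordinates. In any coordinates as above, $M$ is parametrized and oriented by $\Phi(x)=(x,\ph(x),\Psi(x,\ph(x)))$ on a domain containing $\overline B_3$, with $\|\ph\|_{C^{2,\beta}}\le C\kappa_0$. Let $\p:\B_2\to M$ be the nearest point projection, and define
\[
\nu(z)=z-\p(z),\qquad d=|\nu|,\qquad e=|\vec T-\vec M\circ\p|,\qquad\rho(z)=\dist_M(\p(z),\p(0)).
\]
Put $\Ub_t=\{z\in\B_2:\rho<t\}$ and $M_t=M\cap\Ub_t$, and let $V_t\subset\R^m$ be the projection of $M_t$. By homotopy and constancy, $\p_\sharp(T\res\Ub_t)=Q\cur{M_t}$ for $t\le\frac32$. On $\Sigma\cap\B_2$ the vertical displacement $u=y-\ph(x)$ has length comparable to $d$. We will often use that
\begin{equation}\label{stable}
\text{replacing $\ph$ by $\ph+v$ changes $d,e,\rho$ and $\kappa$ by at most $C\|v\|_{C^{2,\beta}}$.}
\end{equation}

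\subsection{First variations}

``Minimal'' always means minimal in $\Sigma$. Where $M$ is minimal it is $C^3$, by elliptic regularity; no bound on its third derivatives will be needed. Let $P$ and $\Pi$ be the orthogonal projections onto $T_{\p(z)}M$ and onto the tangent plane of $T$ at $z$. Put $\Lambda=(1-P)\Pi P$, which plays the role of the derivative of $\nu$. Functions and fields on $M$ are evaluated at $\p(z)$, and $\nabla,\dv$ refer to $M$.

\begin{lemma}\label{variations}
Let $M_R$ be minimal, $r<R\le\frac32$, and $\Rc=\int_{\Ub_r}(d+e)^3$. If a function $\chi$ and a tangent field $Y$ on $M$ are $C^1$ and vanish outside $M_r$, then
\begin{align}
\Big|\int\chi e^2+\nu\cdot\Lambda\nabla\chi\Big|&\le C\kappa\int|\chi|d^2+C\|\chi\|_{C^1}\Rc,\label{V1}\\
\Big|\int d^2\dv Y+2\nu\cdot\Lambda Y\Big|&\le C\|Y\|_{C^1}\Rc,\label{V2}\\
\Big|\int\tfrac12e^2\dv Y-\tr(\Lambda^*\Lambda\nabla Y)\Big|&\le C\kappa\int\big(d^2|\nabla Y|+d(d+e)|Y|\big)+C\|Y\|_{C^1}\Rc.\label{V3}
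\end{align}
\end{lemma}

\begin{proof}
The mean curvature vectors $\Hb_M$ and $\Hb_T$ in $\R^{m+n}$ are the traces of $A_\Sigma$ over the respective tangent planes, and $\int\dv_TW+\Hb_T\cdot W=0$ for compactly supported fields $W$. Both vectors are normal to $\Sigma$ and $\nu$ is a chord of $\Sigma$, so $|\Hb_M\cdot\nu|+|\Hb_T\cdot\nu|\le C\kappa d^2$. Let $A_\nu$ be the endomorphism of $TM$ representing $\nu\cdot A$. Its trace is $\Hb_M\cdot\nu$. We have
\[
D\p=(1-A_\nu)^{-1}P,\qquad P\Pi P=P-\Lambda^*\Lambda+O(e^4),\qquad|\Lambda|^2=e^2+O(e^4).
\]
The last two formulas follow by writing one plane as a graph over the other if $e\le\frac12$, and are trivial otherwise. Also
\begin{equation}\label{jac}
\langle\p^*\mathrm{vol}_M,\vec T\rangle=\frac{1-e^2/2}{\det(1-A_\nu)}=1-\tfrac12e^2+O(\kappa d^2).
\end{equation}
Since $D\nu=1-D\p$, we get $\dv_T\nu=e^2+O(\kappa d^2+(d+e)^3)$. Now $W=\chi\nu$ gives \eqref{V1}. The choice $W=d^2Y$ gives \eqref{V2}, because $d^2$ has gradient $2\nu$ and $|\Hb_T\cdot Y|\le Cd|Y|$.

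For \eqref{V3}, write $\approx$ for equality up to terms whose integrals are bounded by its right side. Let $\tau_i$ be an orthonormal frame of $M$. From $DY=\nabla Y+A(\cdot,Y)$ and the formula for $D\p$,
\[
\dv_T(Y\circ\p)\approx\dv Y-\tr(\Lambda^*\Lambda\nabla Y)+\tr(A_\nu\nabla Y)+\sum_iA(\tau_i,Y)\cdot\Lambda\tau_i .
\]
Let $\nu^\top=\nu+O(\kappa d^2)$ be the projection of $\nu$ to $T_{\p(z)}\Sigma$. The part of $Y$ normal to $\Sigma$ at $z$ is $-A_\Sigma(Y,\nu^\top)+O(\kappa d^2|Y|)$. Moreover $|\Hb_T-\Hb_M|\le C\kappa(d+e)$ and $|D\Hb_M|\le C\kappa$. Hence
\[
\Hb_T\cdot Y\approx-\Hb_M\cdot A_\Sigma(Y,\nu^\top)=\nu^\top\cdot D_Y\Hb_M\approx\nu\cdot D_Y\Hb_M .
\]
Finally consider the $C^1$ form $\omega=\sum_i\big(Y\cdot\tau_i+\nu\cdot A(\tau_i,Y)\big)\,\p^*(\tau_i\lrcorner\,\mathrm{vol}_M)$. By the Codazzi equation, the divergence of the vector-valued tensor $A(\cdot,Y)$ has scalar product $\nu\cdot D_Y\Hb_M+\tr(A_\nu\nabla Y)$ with $\nu$. Using \eqref{jac} and $A(\tau_i,Y)\cdot\mathrm d\nu=A(\tau_i,Y)\cdot\mathrm dz$, we find
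\[
\langle\mathrm d\omega,\vec T\rangle\approx(1-\tfrac12e^2)\dv Y+\nu\cdot D_Y\Hb_M+\tr(A_\nu\nabla Y)+\sum_iA(\tau_i,Y)\cdot\Lambda\tau_i .
\]
Subtracting $T(\mathrm d\omega)=0$ from the first variation along $Y\circ\p$ gives \eqref{V3}.
\end{proof}

\subsection{The cubic error}

For the rest of this section we work under the following hypothesis.

\begin{assumption}\label{H}
$T$ is $\eps$-flat with $\eps\le\kappa_0$, and $M$ is a reference surface with $\kappa\le\kappa_0/2$. For some $R\in[\frac34,\frac32]$, $M_R$ is minimal and
\[
\int_{\Ub_R}d^2\le h^2,\qquad 0<h\le h_0,\qquad h^{a_0}\le\delta\le\tfrac18 .
\]
\end{assumption}

In the proofs of the next two propositions we may lose a margin $C\delta$ instead of $\delta$. Indeed, we can divide $\delta$ by $C$ at the outset and decrease $a_0$ and $h_0$.

\begin{proposition}\label{cubic}
Under Assumption~\ref{H}, $d\le h^\gamma$ on $\spt T\cap\Ub_{R-\delta}$, and
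\[
\int_{\Ub_{R-\delta}}e^2\le C\delta^{-2}h^2,\qquad\int_{\Ub_{R-\delta}}(d+e)^3\le h^{2+\gamma}.
\]
\end{proposition}

\begin{proof}
Put $\Ec(t)=\int_{\Ub_t}e^2$.

\emph{Step 1: rough bounds.} Let $z\in\spt T\cap\Ub_{R-\delta}$ and $s=\frac14\min\{d(z),\delta\}$. The lower mass bound in $\B_s(z)$ gives $s^{m+2}\le Ch^2$, so $d(z)\le Ch^{2/(m+2)}$. Choose $t\in(R-2\delta,R-\delta)$ such that $\partial(T\res\Ub_t)$ has mass at most $C/\delta$. Join this boundary to its image under $\p$ by segments, projected into $\Sigma$ along the $y'$ directions. Minimality gives
\[
\|T\|(\Ub_t)\le Q\mathcal H^m(M_t)+C\delta^{-1}h^{2/(m+2)} .
\]
Integrating \eqref{jac}, we obtain $\Ec(R-2\delta)\le h^{1/(m+2)}$.

\emph{Step 2: for $t\le R-2\delta$,}
\begin{equation}\label{gain}
\int_{\Ub_{t-\delta}}e^3\le C\Ec(t)^{1+\gamma}.
\end{equation}
Let $\sigma=\p_\sharp(e^2\|T\|\res\Ub_t)$. The points $p\in M$ with $\sigma(\overline\B_\ell(p))<\ell^{m+2}$ for all $\ell>0$ form a $\sigma$-null set, since $M$ is $m$-dimensional. For any other $p\in M_{t-\delta}$, let $\ell$ be the largest radius with $\sigma(\overline\B_\ell(p))\ge\ell^{m+2}$. Then $\ell\le\Ec(t)^{1/(m+2)}\ll\delta$.

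Inside $\B_2$, consider cylinders with axis $p+(T_pM)^\perp$. The one of radius $10\ell$ contains $\p^{-1}(\overline\B_{5\ell}(p))$, and the one of radius $40\ell$ lies in $\p^{-1}(\B_{80\ell}(p))$. On this last set $\int e^2\le C\ell^{m+2}$ by the choice of $\ell$, the mass of $T$ is at most $C\ell^m$ by \eqref{jac}, and $|\vec M\circ\p-\vec M(p)|\le C\ell$. So in the larger cylinder $T\res\B_2$ has excess at most $C\ell^2$. It has no boundary there and projects with multiplicity $Q$. By \eqref{planar},
\[
\int_{\p^{-1}(\overline\B_{5\ell}(p))}e^3\le C\ell^{m+2+2\gamma_1}\le C\Ec(t)^\gamma\,\sigma(\overline\B_\ell(p)).
\]
Vitali's covering lemma now gives \eqref{gain}.

\emph{Step 3.} Use \eqref{V1} with $\chi$ the square of a cutoff between $M_{t-2\delta}$ and $M_{t-\delta}$. By Young's inequality, \eqref{gain} and Step~1,
\[
\Ec(t-2\delta)\le C\delta^{-2}h^2+C\delta^{-1}\Ec(t)^{1+\gamma}\le C\delta^{-2}h^2+h^{\gamma/(2m+4)}\Ec(t).
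\]
A fixed number of iterations yields $\Ec(R-C\delta)\le C\delta^{-2}h^2$. The cubic bound follows from \eqref{gain} and $d\le Ch^{2\gamma}$.
\end{proof}

\subsection{Replacing the surface}

The area of $M$ is $\int F(x,\ph,D\ph)\,dx$, where $F(x,y,p)$ and its $p$-derivatives are $C^{2,\eps_0}$ and within $C\mathbf c(\Sigma)$ of the Euclidean ones. Let $\Nc(\ph)=\dv F_p-F_y$ be the Euler--Lagrange operator and $L_\ph$ its linearization, which is formally self-adjoint. The coefficients of $L_\ph$ differ from those of $\Delta$ by at most $C\kappa_0$ in $C^{0,\beta}$. Since $\eps_0=2\beta$, interpolation between $C^0$ and $C^{0,\eps_0}$ shows that they depend on $\ph\in C^{2,\beta}$ in a $\beta$-H\"older way.

\begin{lemma}\label{IFT}
Let $x_*\in B_1$, and let $g\in C^{0,\beta}(\overline B_3)$ and $y_*\in\R^{\bar n}$ be small. There is $v\in C_c^{2,\beta}(B_3)$ with
\[
\Nc(\ph+v)=\Nc(\ph)+g\ \text{ in }B_2,\qquad v(x_*)=y_*,\qquad\|v\|_{C^{2,\beta}}\le C(\|g\|_{C^{0,\beta}}+|y_*|).
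\]
If $g=L_\ph v_0$ and $y_*=v_0(x_*)$ for some $v_0\in C^{2,\beta}_c(B_2)$, then $\|v-v_0\|_{C^{2,\beta}}\le C\|v_0\|_{C^{2,\beta}}^{1+\beta}$.
\end{lemma}

\begin{proof}
On the maps in $C^{2,\beta}(\overline B_3)$ that are constant on $\partial B_3$, the operator $v\mapsto(\Delta v,v(x_*))$ is an isomorphism onto $C^{0,\beta}\times\R^{\bar n}$. The same therefore holds with $L_\ph$ in place of $\Delta$. The inverse function theorem gives a solution in $B_3$. In the second case it satisfies $\|L_\ph(v-v_0)\|_{C^{0,\beta}}\le C\|v\|_{C^{2,\beta}}^{1+\beta}$. Finally multiply $v$ by a cutoff equal to $1$ on $B_2$.
\end{proof}

We measure how far $M$ is from the average of $T$ by the coordinate-free quantity
\[
b(M,t)=\sup\Big\{\int\zeta\cdot\nu\ :\ \zeta\in C^1_c(\Ub_t;\R^{m+n}),\ \|\zeta\|_{C^1}\le1\Big\}.
\]

\begin{proposition}\label{refit}
Under Assumption~\ref{H}, put $b=b(M,R)$, so that $b\le Ch$. There is a reference surface $\tilde M$ such that $\tilde M_{R-\delta}$ is minimal and
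\[
\|\tilde\ph-\ph\|_{C^{2,\beta}}\lesssim b+h^{1+\beta},\qquad b(\tilde M,R-\delta)\lesssim h^{1+\beta}.
\]
Moreover, $d\lesssim\eps+b+h^2$ on $\spt T\cap\Ub_{R-\delta}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the average.} Let $T'=T\res\Ub_{R-\delta}$. On its support $d\le h^\gamma\ll\delta$. So over $V_{R-2\delta}$ it has no boundary and projects with multiplicity $Q$. Writing $dx=dx^1\wedge\dots\wedge dx^m$, define $\bar u\in L^1$ by
\[
Q\int\xi\cdot\bar u\,dx=T'\big(\xi(x)\cdot u\,dx\big).
\]
Taylor expansion at $\Phi(x)$ gives $\nu=\mathsf B(x)u+O(d^2)$ and $\langle dx,\vec T\rangle=j(x)+O(d+e)$. Here $\mathsf B$ and $j$ are $C^1$-close to the inclusion of $\R^{\bar n}$ and to $1$. By Proposition~\ref{cubic}, for $\zeta\in C^1_c(\Ub_{R-2\delta})$,
\begin{equation}\label{convert}
\Big|\int\zeta\cdot\nu-Q\int\bar u\cdot j^{-1}\mathsf B^*(\zeta\circ\Phi)\,dx\Big|\le C\|\zeta\|_{C^1}\int_{\Ub_{R-\delta}}d(d+e)\lesssim h^2\|\zeta\|_{C^1}.
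\end{equation}
Every $\xi\in C^1_c(V_{R-2\delta})$ has the form $j^{-1}\mathsf B^*(\zeta\circ\Phi)$ with $\|\zeta\|_{C^1}\le C\|\xi\|_{C^1}$. Thus $\|\bar u\|_*\lesssim b+h^2$, where $\|\cdot\|_*$ is the norm dual to $C_c^1(V_{R-2\delta})$.

\emph{Step 2: its equation.} Write $L=L_\ph$. We claim that
\begin{equation}\label{weak}
\Big|\int\bar u\cdot L\xi\,dx\Big|\lesssim h^{1+\beta}\|\xi\|_{C^1}\qquad\text{for }\xi\in C^2_c(V_{R-2\delta}).
\end{equation}
The first variation of $T'$ under the deformation $y\mapsto y+t\xi(x)$ of $\Sigma$ vanishes. Where $e\le\frac12$, the tangent plane of $T$ has a slope $D\ph+q$ with $|q|\le C(d+e)$. There the integrand of this first variation is
\[
(F_p\cdot D\xi+F_y\cdot\xi)(x,\ph+u,D\ph+q)\,\langle dx,\vec T\rangle .
\]
Expand in $(u,q)$. Up to an error $C(d+e)^{1+\beta}\|\xi\|_{C^1}$, we get the value on $\vec T$ of the form
\[
(F_p\cdot D\xi+F_y\cdot\xi)\,dx+\sum_i\mathsf a^i\cdot\mathrm du\wedge(\partial_i\lrcorner\,dx)+\mathsf b\cdot u\,dx .
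\]
Here $\mathsf a=F_{pp}D\xi+F_{py}\xi$ and $\mathsf b=F_{yp}D\xi+F_{yy}\xi$, and the derivatives of $F$ are taken at $(x,\ph,D\ph)$. Where $e>\frac12$ the same error bound is trivial. The first term of the form integrates to zero because $M_R$ is minimal. By Stokes' theorem the other two give $-Q\int\bar u\cdot(\dv\mathsf a-\mathsf b)=-Q\int\bar u\cdot L\xi$. Proposition~\ref{cubic} and H\"older's inequality now yield \eqref{weak}.

\emph{Step 3: the correction.} Let $L^{-1}$ solve the Dirichlet problem in $B_3$. The $W^{2,2m}$ estimate gives $\|L^{-1}g\|_{C^1}\le C\|g\|_{L^{2m}}$. Take a cutoff $\chi$ between $V_{R-3\delta}$ and $V_{R-2\delta}$. By \eqref{weak} and duality there is $\psi$ with $\|\psi\|_{L^1}\lesssim h^{1+\beta}$ and
\[
\int\psi\cdot g\,dx=\int\bar u\cdot L(\chi L^{-1}g)\,dx\qquad\text{for all }g\in C^{0,\beta}(\overline B_3).
\]
Taking $g=L\xi$ shows that $L(\bar u-\psi)=0$ in $V_{R-3\delta}$ in the sense of distributions. The leading coefficients of $L$ are $C^{1,\beta}$, so $\bar u-\psi$ is $C^{2,\beta}$ there. By the usual interpolation argument, the interior Schauder estimate holds with $\|\cdot\|_*$ as its lower order norm. Therefore
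\[
\|\bar u-\psi\|_{C^{2,\beta}(V_{R-4\delta})}\lesssim\|\bar u\|_*+\|\psi\|_{L^1}\lesssim b+h^{1+\beta}.
\]
Let $v_0$ be $\bar u-\psi$ times a cutoff between $V_{R-5\delta}$ and $V_{R-4\delta}$. Apply Lemma~\ref{IFT} with $g=Lv_0$, $x_*=0$ and $y_*=v_0(0)$, and set $\tilde\ph=\ph+v$. Then $v$ obeys the required bound, and $\Nc(\tilde\ph)=0$ in $V_{R-5\delta}$. On this set the average relative to $\tilde\ph$ is $\bar u-v=\psi+v_0-v$, whose $L^1$ norm is $\lesssim h^{1+\beta}$. By \eqref{stable}, $\tilde M$ is a reference surface and \eqref{convert} holds for it too. This bounds $b(\tilde M,R-6\delta)$.

\emph{Step 4.} Since $|y|\le\eps$ on $\spt T'$, we have $\|\ph\|_*\le\|\bar u\|_*+C\eps$. In $V_R$ the map $\ph$ solves the linear system $\big(\int_0^1L_{t\ph}\,dt\big)\ph=-\Nc(0)$, and $\|\Nc(0)\|_{C^{0,\beta}}\le C\eps$. The same interior estimate gives $|\ph|\lesssim\eps+b+h^2$ in $V_{R-3\delta}$, which proves the last assertion.
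\end{proof}

\section{The Frequency Function}

With $w=(r^2-\rho^2)_+$, define
\[
H(r)=\int d^2w,\qquad D(r)=\frac14\int e^2w^2,\qquad I(r)=\frac{D(r)}{H(r)},\qquad\eta(r)=\frac1{H(r)}\int_{\Ub_r}(d+e)^3 .
\]
The functions $H$ and $D$ are Lipschitz and nondecreasing.

\begin{lemma}\label{freq}
Let $M_R$ be minimal, $R\le\frac32$. For almost every $r\in[\frac14,R)$ with $H(r)>0$ and $\eta(r)\le1$,
\[
r(\log H)'=m+2+2I+O(\kappa+\eta),\qquad r\big(\log(1+I)\big)'\ge-C(\kappa+\eta).
\]
\end{lemma}

\begin{proof}
The field $X=\rho\nabla\rho$ on $M_R$ satisfies $\nabla X=\mathrm{Id}+O(\kappa)$, by the Gauss equation and Hessian comparison. Also $\nabla w=-2X$ and $|X|^2=r^2-w$ in $M_r$. Put $E=\int w\,\nu\cdot\Lambda X$ and $G=\int w|\Lambda X|^2$, so that $E^2\le HG$. Note that $rH'=2r^2\int_{\Ub_r}d^2$ and $rD'=r^2\int e^2w$. Use \eqref{V1} with $\chi=w^2$, \eqref{V2} with $Y=wX$ (by approximation), and \eqref{V3} with $Y=w^2X$. We get
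\begin{align*}
D&=E+O(\kappa+\eta)H,\\
rH'&=(m+2)H+2E+O(\kappa+\eta)H,\\
rD'&=(m+2)D+2G+O(\kappa+\eta)(H+D).
\end{align*}
The first two lines give the first claim. All three together give
\[
rI'\ge2\frac EH\Big(\frac EH-I\Big)-C(\kappa+\eta)(1+I)\ge-C(\kappa+\eta)(1+I).\qedhere
\]
\end{proof}

\section{Uniform bounds on the frequency function}\label{s:bounds}

\begin{definition}
Let $T$ be $\bar\eps$-flat and let $M$ be a reference surface. Put $h=H(1)^{1/2}$ and $\delta=h^a$. We say that $M$ is \emph{adapted} to $T$ if $\kappa\le\kappa_0/2$, $0<h\le h_0^2$, and
\begin{enumerate}
\item[(A1)] $M_{1+\delta}$ is minimal and $\int_{\Ub_{1+\delta}}d^2\le(h/\delta)^2$;
\item[(A2)] $b(M,1+\delta)\le h^{1+\beta/2}$;
\item[(A3)] $(1+I(1))\,\delta\le1$.
\end{enumerate}
\end{definition}

We take $a\le a_0/2$ so small that each factor $C\delta^{-C}$ arising below from $\delta=h^a$ is at most $h^{-\gamma/8}$. An adapted surface satisfies Assumption~\ref{H} with $R=1+\delta$ and with $h/\delta$ in place of $h$. If $T$ is $\eps$-flat, $\eps\le\bar\eps$, the last part of Proposition~\ref{refit} gives $h\lesssim\eps+h^{1+\beta/2}$. Together with Proposition~\ref{cubic}, this shows that
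\begin{equation}\label{small}
h\le\sqrt\eps,\qquad\int_{\Ub_1}(d+e)^3\le h^{2+\gamma/2}.
\end{equation}

\begin{theorem}\label{bound}
Let $z_0$ be rigid, and let $T_{z_k,r_k}$ converge to a flat blow-up at $z_0$. Along a subsequence there are $s_k\in[4r_k,8r_k]$ and surfaces adapted to $T_{z_k,s_k}$ with $h_k\to0$ and $\sup_kI_k(1)<\infty$.
\end{theorem}

The proof rests on two lemmas. The first continues an adapted surface to a smaller scale, and the second produces one. For a large constant $C_1$, put
\[
\mu=\kappa+h^{\gamma/4},\qquad\mathcal J=\log(1+I(1))+C_1\mu .
\]

\begin{lemma}\label{step}
Let $M$ be adapted to $T$, and let $\lambda=\exp(-10\delta)$. If $T_{0,\lambda}$ is $\bar\eps$-flat, it has an adapted surface whose data satisfy
\[
\mathcal J_+\le\max\{\mathcal J,\ C_1+\log4\},\qquad h_+\ge\lambda^{C(1+I(1))}h .
\]
\end{lemma}

\begin{proof}
Consider an interval $[r,1]\subset[\lambda,1]$ on which $H\ge h^{2+\gamma/4}$. There $\kappa+\eta\le\mu$ by \eqref{small}. Lemma~\ref{freq} gives $1+I\le2(1+I(1))\le2/\delta$, and then $H\ge ch^2$. By continuity these bounds hold on all of $[\lambda,1]$.

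Take $\tilde M$ from Proposition~\ref{refit}. Then $\tilde M_1$ is minimal, $b(\tilde M,1)\lesssim h^{1+\beta}$ and $\|\tilde\ph-\ph\|_{C^{2,\beta}}\lesssim h^{1+\beta/2}$. By \eqref{stable} and $\int_{\Ub_1}(d^2+e^2)\lesssim h^2$, the replacement changes $H(\lambda)$ and $D(\lambda)$ by $\lesssim h^{2+\beta/2}$, hence by at most $\delta\mu h^2$.

The new surface is $\lambda^{-1}\tilde M\cap\B_4$. Its data are $h_+^2=\lambda^{-m-4}\tilde H(\lambda)$ and $I_+=\tilde I(\lambda)$. By Lemma~\ref{freq} and \eqref{stable}, for all $r\in[\lambda,1]$,
\begin{equation}\label{ode}
\log\frac{h_+}h=\int_\lambda^1(1-I(t))\frac{dt}t+O(\delta\mu),\qquad\log\frac{1+I_+}{1+I(r)}\le C\delta\mu,\qquad\kappa_+\le\lambda\kappa+\delta h .
\end{equation}
This gives the lower bound for $h_+$. It also gives $\kappa_+\le\kappa_0/2$ and $ch\le h_+\le2h\le2\sqrt{\bar\eps}\le h_0^2$. In particular $\delta_+\le2\delta$ and $\lambda(1+\delta_+)\le1-7\delta$. So (A2) follows from the bound on $b(\tilde M,1)$. Condition (A1) follows from \eqref{stable} and $\int_{\Ub_{1-\delta}}d^2\le h^2/\delta$, which has a factor $\delta$ to spare.

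It remains to check (A3) and the bound on $\mathcal J_+$. Both are clear if $I_+\le3$. If $I_+>3$, then \eqref{ode} gives $I\ge\frac52$ on $[\lambda,1]$. Hence $h_+\le\lambda h$ and $\mu_+\le(1-\gamma\delta)\mu$. Therefore
\[
\log\frac{(1+I_+)\delta_+}{(1+I(1))\delta}\le C\delta\mu-10a\delta\le0,\qquad\mathcal J_+-\mathcal J\le(C-C_1\gamma)\delta\mu\le0,
\]
because $\mu$ is small compared with $a$, and $C_1$ is large.
\end{proof}

\begin{lemma}\label{start}
Suppose that $T_{0,r}$ is $\bar\eps$-flat for all $r\in[\frac34,1]$, and let $J\ge j_0$ be an integer. Then one of the following holds:
\begin{enumerate}[(a)]
\item some reference surface for $T$ has $\int_{\Ub_{3/4}}d^2\le4^{-J}$;
\item for some $r\in[\frac34,1]$, $T_{0,r}$ has an adapted surface with $I(1)\le J^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R_{j_0}=1$ and $R_{j+1}=R_j-4j^{-2}$, so that $R_j>\frac34$ for all $j\ge j_0$. We try to construct reference surfaces $M^j$, minimal up to radius $R_j$, with
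\begin{equation}\label{try}
\int_{\Ub_{R_j}}d^2\le4^{-j}.
\end{equation}
Since $\bar\eps\ll2^{-j_0}$, Lemma~\ref{IFT} with $\ph=0$, $g=-\Nc(0)$ and $y_*=0$ provides $M^{j_0}$. Given $M^j$, obtain $M^{j+1}$ from Proposition~\ref{refit} with $h=2^{-j}$ and $\delta=j^{-2}$. The increments are at most $j^C2^{-j}$ in $C^{2,\beta}$, so $\kappa$ stays below $\kappa_0/2$. If \eqref{try} holds up to the index $J$, we have (a).

Otherwise \eqref{try} first fails for some $M^{j+1}$ with $j<J$. Put $r=R_j-3j^{-2}$ and $t=r+j^{-2}$. This surface is minimal up to radius $t$. Propositions~\ref{cubic} and~\ref{refit}, \eqref{stable} and the failure of \eqref{try} give
\[
\int_{\Ub_t}(d^2+e^2)\le j^C4^{-j},\qquad b(M^{j+1},t)\le j^C2^{-(1+\beta)j},\qquad H(r)\ge j^{-2}4^{-j-1}.
\]
After rescaling by $r$ we have $j^{-C}\le2^jh\le j^C$ and $I(1)\le j^C$. Since $h^a$ is exponentially small in $j\ge j_0$, the rescaled surface is adapted.
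\end{proof}

\begin{proof}[Proof of Theorem~\ref{bound}]
Let $t_k$ be the supremum of those $t\le1$ for which $T_{z_k,r}$ is $\bar\eps$-flat for all $r\in[r_k,t]$. Since the blow-up is flat, $t_k/r_k\to\infty$. Pass to a subsequence along which $t_k\to t$ and $T_{z_k,t_k/2}\to T^*$.

We claim that $0\in\Sing T^*$. If $t>0$, then $T^*=T_{z_0,t/2}$ and this is clear. If $t=0$, then $T^*$ is a blow-up at $z_0$. It is not flat, by the maximality of $t_k$, so the claim follows from rigidity.

Apply Lemma~\ref{start} to $T_{z_k,t_k/2}$. Suppose that for every $J$, alternative (a) held for infinitely many $k$. Then a subsequence of the surfaces would converge to a $C^{2,\beta}$ surface containing $\spt T^*\cap\B_{1/2}$. By the constancy theorem $0$ would be regular for $T^*$. Hence (b) holds with one $J$ for all large $k$.

Starting from (b), apply Lemma~\ref{step} repeatedly while the scale exceeds $8r_k$. The quantity $\mathcal J$, and with it $I(1)$, stays bounded independently of $k$ and of the number of steps. For fixed $k$, the lower bound in that lemma keeps $h$, hence $\delta$, away from zero. So after finitely many steps we reach a scale $s_k\in[4r_k,8r_k]$. Finally $T_{z_k,s_k}$ is $\eps_k$-flat with $\eps_k\to0$, so $h_k\to0$ by \eqref{small}.
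\end{proof}

\section{Persistence of $Q$-points}\label{s:persist}

In the next two propositions $T_k$ is $\eps_k$-flat with $\eps_k\to0$, and $M^k$ is a reference surface for $T_k$. We assume that $\kappa\le\kappa_0/2$, that $M^k_1$ is minimal, and that $H_k(1)\le h_k^2$ for some positive numbers $h_k\to0$. We write $u_k=y-\ph_k(x)$, and cylinders are intersected with $\B_2$.

\begin{proposition}\label{limit}
There is a locally Dir-minimizing map $f:B_{1/2}\to\mathcal A_Q(\R^{\bar n})$ with $\|f\|_{W^{1,2}}\le C$ such that, along a subsequence,
\begin{equation}\label{conv}
\int_{\Cy_{1/2}}\phi(x,u_k/h_k)\,d\|T_k\|\longrightarrow\int_{B_{1/2}}\sum_i\phi(x,f_i(x))\,dx
\end{equation}
for every continuous $\phi$ of at most quadratic growth.
\end{proposition}

\begin{proof}
Proposition~\ref{cubic} applies with $R=\frac78$, $\delta=\frac18$ and $h=3h_k$. In particular $\ph_k\to0$ uniformly on $B_{2/3}$, hence in $C^2$.

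Push $T_k\res\Cy_{2/3}$ forward to $\R^{m+\bar n}$ by $(x,u_k)$. The image has tilt $\hat e\le C(d+e)$ relative to $\R^m$. Let $\mathbf e$ be its excess measure, and let $\mathbf f(Z)$ be the integral of $\hat e^3$ over $Z\times\R^{\bar n}$. The total mass of $\mathbf f$ is at most $Ch_k^{2+\gamma}$. Put $\lambda=h_k^{\gamma/6}$. From $\hat e^2\le s^2+\hat e^3/s$ with $s^2=\lambda^2/(2Q)$ we get
\[
\mathbf e(Z)\le\tfrac12\lambda^2|Z|+C\lambda^{-1}\mathbf f(Z)\qquad\text{for all Borel }Z.
\]
So where the maximal function of $\mathbf e$ is at least $\lambda^2$, that of $\mathbf f$ is at least $c\lambda^3$. The measure of this set, and the mass above it, are therefore at most $Ch_k^{2+\gamma/2}$. Let $h_kf_k$ be the map on $B_{1/2}$ given by Theorem~\ref{approx}(a). For a Lipschitz $Q$-valued map $g$, let $\mathbf G_k(g)$ be the graph of $\ph_k+h_kg$, lifted to the ambient manifold of $T_k$. Then
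\[
\|f_k\|_{W^{1,2}}\le C,\qquad h_k\|f_k\|_{W^{1,\infty}}\to0,\qquad\mathbf M\big(T_k\res\Cy_{1/2}-\mathbf G_k(f_k)\big)=o(h_k^2).
\]
A subsequence of $f_k$ converges in $L^2$ to some $f$, and \eqref{conv} follows.

Suppose that $g_k$ is bounded in $W^{1,2}$, that $h_k\|g_k\|_{W^{1,\infty}}\to0$, and that $g_k=f_k$ near $\partial B_{1/2}$. Comparing $T_k$ with $T_k+\mathbf G_k(g_k)-\mathbf G_k(f_k)$ gives $\mathbf M(\mathbf G_k(f_k))\le\mathbf M(\mathbf G_k(g_k))+o(h_k^2)$. Expand both masses to second order around $\ph_k$. The linear terms agree because $M^k_1$ is minimal, and so
\begin{equation}\label{almostmin}
\int|Df_k|^2\le\int|Dg_k|^2+o(1).
\end{equation}

Now let $g\in W^{1,2}$ equal $f$ outside $B_t$, $t<\frac12$, and let $\sigma>0$. Along a subsequence, there is an annulus $B_{t''}\setminus B_{t'}$ with $t<t'<t''<\frac12$ on which $f$ and all the $f_k$ have energy less than $\sigma$. By Lipschitz truncation, choose $g_k'\to g$ in $L^2$ with $|Dg_k'|\to|Dg|$ in $L^2$ and $h_k\|g'_k\|_{W^{1,\infty}}\to0$. Recall that $\mathcal A_Q$ is bi-Lipschitz to a Lipschitz retract of a Euclidean space \cite[Theorem~2.1]{DS1}. Interpolating there and retracting, we get $g_k$ equal to $g_k'$ in $B_{t'}$ and to $f_k$ outside $B_{t''}$. Its energy on the annulus is at most $C\sigma+o(1)$. By \eqref{almostmin} and lower semicontinuity, $\int_{B_{t'}}|Df|^2\le\int_{B_{t'}}|Dg|^2+C\sigma$. Since $f=g$ outside $B_t$ and $\sigma$ is arbitrary, $f$ is Dir-minimizing in $B_t$.
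\end{proof}

The next proof is a blow-up argument in the manner of \cite{Sim2}.

\begin{proposition}\label{persist}
Suppose that $q_k\in\overline\B_{1/4}$, $\Theta(T_k,q_k)\ge Q$ and $q_k\to(\bar x,0,0)$. Then $f(\bar x)=Q\cur{\bar y}$ for some $\bar y$.
\end{proposition}

\begin{proof}
Put $y_k=u_k(q_k)\to0$ and $\tilde h_k=h_k+|y_k|$. Lemma~\ref{IFT} with $g=0$ gives a surface $\tilde M^k$ through $q_k$, minimal over $B_{3/4}$, with $\|\tilde\ph_k-\ph_k\|_{C^{2,\beta}}\le C|y_k|$. For $s\le\frac18$ let
\[
N_k(s)^2=s^{-m}\int_{\B_s(q_k)}\dist(\cdot,\tilde M^k)^2,\qquad\text{so that}\quad N_k(s)\le C\min\{s,\ s^{-m/2}\tilde h_k\}.
\]
Put $\Gamma_k=\sup_ss^{-\alpha/2}N_k(s)$, with $\alpha$ from Theorem~\ref{linear}. We claim that $\Gamma_k/\tilde h_k$ is bounded.

Suppose that it tends to infinity along a subsequence. Choose $\sigma_k$ with $N_k(\sigma_k)\ge\frac12\Gamma_k\sigma_k^{\alpha/2}$. Then $\sigma_k\to0$, and
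\begin{equation}\label{growth}
N_k(t\sigma_k)\le2t^{\alpha/2}N_k(\sigma_k)\le Ct^{\alpha/2}\sigma_k\qquad\text{for }t\sigma_k\le\tfrac18 .
\end{equation}
Fix a large $\ell$. By monotonicity, the mass ratios of $T_k$ at $q_k$ tend to $Q$ uniformly for radii at most $\frac18$. So a subsequence of $(T_k)_{q_k,\ell\sigma_k}$ converges to a cone of density $Q$, while the rescaled surfaces $\tilde M^k$ converge to $\R^m$. For this cone, $\int_{\B_t}\dist(\cdot,\R^m)^2$ is homogeneous of degree $m+2$ in $t$, but is $O(t^{m+\alpha})$ by \eqref{growth}. Hence the cone is $\pm Q\cur{\R^m}$, and $N_k(\sigma_k)/\sigma_k\to0$.

By \eqref{growth} we can now apply Proposition~\ref{limit} to the rescaled currents and surfaces, with $C\ell^{\alpha/2-1}N_k(\sigma_k)/\sigma_k$ in place of $h_k$. The limit $f'$ satisfies
\[
\int_{B_t}|f'|^2\le Ct^{m+\alpha}\quad(t\le\tfrac12),\qquad\int_{B_{1/\ell}}|f'|^2\ge c\,\ell^{-m-\alpha},
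\]
with constants independent of $\ell$. The first bound forces $f'(0)=Q\cur0$. Theorem~\ref{linear} then gives $|f'(x)|\le C|x|^\alpha$ in $B_{1/4}$. For large $\ell$ this contradicts the second bound, and the claim is proved.

On $\spt T_k\cap\B_s(q_k)$ we have $|u_k-y_k|\le C\dist(\cdot,\tilde M^k)+C|y_k|s$. By the claim, there is $C'$ independent of $k$ and $s$ with
\begin{equation}\label{holder}
s^{-m}\int_{\B_s(q_k)}|u_k-y_k|^2\le C'\tilde h_k^2s^\alpha .
\end{equation}
The lower mass bound gives $|y_k|^2\le Cs^{-m}h_k^2+CC's^\alpha\tilde h_k^2$. Fixing a small $s$, we see that $y_k/h_k$ is bounded. Let $\bar y$ be one of its limit points. Divide \eqref{holder} by $h_k^2$, let $k\to\infty$ using \eqref{conv}, and then let $s\to0$. This gives $f(\bar x)=Q\cur{\bar y}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
Apply Proposition~\ref{limit} to $T_k=T_{z_k,s_k}$ and the adapted surfaces of Theorem~\ref{bound}. We may assume that the coordinate systems and the ratios $r_k/s_k$ converge.

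On $\spt T_k\cap\Cy_{1/2}$ we have $\nu=(0,u_k,0)+o(|u_k|)$. So (A2) and \eqref{conv} give $\boldsymbol\eta\circ f\equiv0$. Since $I_k(1)$ is bounded and $h_k\to0$, the continuity argument that opens the proof of Lemma~\ref{step} works on all of $[\frac14,1]$. It gives $\liminf_kH_k(\frac14)/h_k^2>0$, so $f\not\equiv Q\cur0$. By Proposition~\ref{persist}, a dilate of $S_\infty$ lies in $\{f=Q\cur0\}$. Theorem~\ref{linear} concludes the proof.
\end{proof}

\section{Proof of the covering lemma in Section~\ref{s:prelim}}\label{s:cover}

\begin{proof}[Proof of Lemma~\ref{cover}]
We claim that there are $r_0,\lambda>0$ with the following property. If $z\in S$, $|z-z_0|\le2r_0$ and $r\le r_0$, then $S\cap\overline\B_r(z)$ is covered by finitely many closed balls centered in it, with radii $\rho_i\ge\lambda r$ and $\sum\rho_i^s\le(r/2)^s$.

If not, take counterexamples $(z_k,r_k)$ for $r_0=\lambda=1/k$ and pass to a limit $S_\infty$. Cover it by finitely many open balls whose radii $t_i$ satisfy $\sum(4t_i)^s\le1$. For large $k$ these balls cover $S_{z_k,r_k}\cap\overline\B_1$. Recentering and doubling them gives a contradiction.

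Given $t<r_0$, start from $\overline\B_{r_0}(z_0)$ and repeatedly replace each ball of radius greater than $t$ by such a cover. Radii at least halve at each replacement, so the centers stay within $2r_0$ of $z_0$ and the process stops. The final radii are at most $t$ and at least $\lambda t$, and their $s$-th powers sum to at most $r_0^s$. Hence there are at most $(r_0/\lambda t)^s$ balls.
\end{proof}

\section{Points of non-integer density}\label{s:nonint}

We may now apply \eqref{Almgren}, which was proved in Section~\ref{s:reduction}, to the blow-ups themselves.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{cover} and the compactness of $S$, it suffices to show that $\dimH S_\infty\le m-2$ for every blow-up at every $z_0\in S$. This follows from \eqref{Almgren} whenever $S_\infty\subset\Sing T_\infty$.

If $Q=1$, the regular points of $T_\infty$ have multiplicity one by \eqref{densities}. Allard's theorem then gives $S_\infty\subset\Sing T_\infty$.

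Let $Q\ge2$, so that $\Theta(T,z_0)<\min\{Q+1,Q\Theta_*\}$. We show that $T_\infty$ is flat whenever $S_\infty$ meets $\Reg T_\infty$. Since $0\in S_\infty$, this also shows that $z_0$ is rigid, and Theorem~\ref{flat} then finishes the proof.

Let $W$ be a component of $\Reg T_\infty$ that meets $S_\infty$. By \eqref{densities} its multiplicity is $Q$. The locally flat $(m-1)$-chain $\partial\cur W$ is supported in $\Sing T_\infty$, which is $\mathcal H^{m-1}$-null. Hence $\partial\cur W=0$ by \cite[4.1.20]{Fed}. Thus $\cur W$ and $T_\infty-Q\cur W$ are minimizing currents without boundary. The first has density at least $1$ at infinity. So the second has density less than $1$ at infinity, and it vanishes. The density of $\cur W$ at infinity is at most $\Theta(T,z_0)/Q<\Theta_*$, so it equals $1$. This is the only use of \eqref{gap}. By monotonicity, $T_\infty$ is $Q$ times a plane.
\end{proof}

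\begin{proof}[Proof of Lemma~\ref{nonint}]
Apply Lemma~\ref{cover} to the compact set $\Sing_{\ge Q+\eps}T\cap K$. As in \eqref{densities}, every limit set lies in $\{Q+\eps\le\Theta(T_\infty,\cdot)<Q+1\}$. This consists of points of non-integer density, so the stratification gives the bound.
\end{proof}

\end{document}
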